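\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{question}[lemma]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\Pr}{\mathrm P}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\tc}{t_{\mathrm c}}

\begin{document}
\title{Infinite collision clusters in the hard-sphere gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fill $\R^d$, $d\ge2$, with a gas of hard spheres in thermal equilibrium and let it evolve by free flight and elastic collisions. Join two spheres by an edge once they have collided. At low density the components of this graph remain finite for a short time; this is Sinai's cluster dynamics. We show that cluster dynamics breaks down in finite time: at every fixed, sufficiently small density, an infinite cluster almost surely appears within a bounded number of mean free times. The infinite deterministic gas therefore undergoes a percolation transition in time. As the density tends to zero, the critical time stays between a positive constant and $2+o(1)$ mean free times.
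\end{abstract}

\tableofcontents

\section{Introduction}

We study infinitely many balls of unit diameter and unit mass in $\R^d$, $d\ge 2$, which move along straight lines and collide elastically. The initial configuration is drawn from the equilibrium state of activity $\eps>0$. That is, the centers form the hard-core Gibbs point process of activity $\eps$, and the velocities are independent with the standard Gaussian density $M$. For small $\eps$ this state is unique, and its density is $(1+O(\eps))\eps$. Alexander \cite{Al} proved that the motion is a.s.\ defined for all times and preserves the state. All the randomness lies in the initial configuration.

The \emph{collision graph} $G_t$ has the particles as its vertices, two of them being adjacent if they collide during $[0,t]$. Its components are the \emph{clusters at time $t$}, also known as dynamical or Bogolyubov clusters. While all clusters are finite, the infinite system is a union of finite systems which do not interact. Sinai \cite{Si72,Si74} used this property, called \emph{cluster dynamics}, to construct the evolution of infinite gases. In simulations of hard discs, Gabrielov, Keilis-Borok, Sinai and Zaliapin \cite{GKSZ} found that a dominant cluster emerges abruptly at a critical time, as in percolation. For the infinite gas, the existence of this transition amounts to the following question.

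\begin{question}\label{q:main}
Fix a small positive density. Does $G_t$ have an infinite cluster for some finite $t$?
\end{question}

\begin{definition}[Critical time]
Let $\tc(\eps)$ be the infimum of the times $t$ at which $G_t$ has an infinite cluster with positive probability.
\end{definition}

The equilibrium state is ergodic under spatial translations, so the probability in question is $0$ for $t<\tc$ and $1$ for $t>\tc$. The natural unit of time is Boltzmann's \emph{mean free time} $\tau_\eps:=1/(\eps\bar\nu)$, where
\[
\nu(u):=\int_{\R^d}\int_{S^{d-1}}((u-v)\cdot n)_+\,M(v)\,dn\,dv,\qquad \bar\nu:=\int_{\R^d}\nu(u)M(u)\,du .
\]
Our main result answers Question \ref{q:main} affirmatively.

\begin{maintheorem}\label{thm:main}
Let $d\ge2$.
\begin{itemize}
\item[(i)] There is $c=c(d)>0$ such that, for all small $\eps$, a.s.\ every cluster at time $c\tau_\eps$ is finite.
\item[(ii)] For every $A>2$ there are $\eps_0,\theta>0$, depending only on $d$ and $A$, such that for every $\eps\in(0,\eps_0)$ there is a.s.\ an infinite cluster at time $A\tau_\eps$. The particles in infinite clusters then have intensity at least $\theta\eps$.
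\end{itemize}
In particular $0<\tc(\eps)<\infty$ for all small $\eps$, and $c\le \tc(\eps)/\tau_\eps\le 2+o(1)$ as $\eps\to0$.
\end{maintheorem}

\begin{remark}
Part (i) is of a classical type \cite{Si74,Ma,BGSS}, and we obtain it along the way. The new statement is (ii). It holds at a fixed density and in infinite volume; no Boltzmann--Grad limit is taken. Such a statement does not follow from the presence of large clusters in bounded regions with high probability, because an invariant percolation on $\Z^d$ can have marginals arbitrarily close to $1$ and only finite components. One must also control the spatial dependence created by the dynamics.
\end{remark}

\subsection{Related work}

Malyshev \cite{Ma} proved exponential bounds on cluster sizes in infinite systems, for a small fraction of the mean free time and assuming bounded speeds. Patterson, Simonella and Wagner \cite{PSW} formally derived the cluster size distribution in the Boltzmann--Grad limit, and showed that for Maxwell molecules it loses mass in finite time. For stochastic particle systems of Kac type, the cluster process and its transition are studied in \cite{PSW2,HP}. The closest result for deterministic hard spheres is that of Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS}. They derive the limiting cluster process on the torus for short times, when all clusters are still small.

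Several other quantities are understood for long times in the Boltzmann--Grad limit. These include the motion of a tagged particle \cite{BLLS,BGS}, the size of backward clusters, which are built from time-ordered chains of collisions \cite{PS}, and the one-particle density out of equilibrium \cite{DHM}. We do not use these theorems. We know of no earlier proof that an infinite cluster forms in the infinite hard-sphere gas, at any density.

Hermon, Morris, Qin and Sly \cite{HMQS} study the graph of meetings of a Poisson system of independent random walks, and show that on non-amenable graphs it percolates in finite time. Two devices from their analysis have counterparts below: following a particle in both directions of time from the moment at which it is found, and planting a pair of particles so as to create a single new connection. For hard spheres there is no monotonicity, since a planted particle destroys collisions as well as creating them.

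\subsection{Organization of the paper and outline of the method}

In \S\ref{s:prelim} we collect the facts about the equilibrium state that we use. The main one is the Georgii--Nguyen--Zessin (GNZ) formula. By stationarity, it allows us to insert particles at any time we like.

In \S\ref{s:local} we show that an inserted particle alters only polylogarithmically many trajectories, and that the dynamics in a box can be computed from the initial data near that box. In \S\ref{s:probe} we deduce that a prescribed path avoids all the particles with the probability predicted by kinetic theory, for arbitrarily many mean free times.

In \S\ref{s:large} we show that after two mean free times a positive fraction of the particles lie in large clusters. The key step is \S\ref{s:merge}. There we link two nearby clusters by inserting two particles which collide with each other, then hit one cluster each, and disturb nothing else. Since few collisions can merge two large clusters, nearby large clusters must typically coincide. This replaces the sprinkling argument for random graphs \cite{AKS}.

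In \S\ref{s:block} we apply this estimate twice to obtain a block event of high probability. In \S\ref{s:proof} we prove Theorem \ref{thm:main}(ii) by a Peierls argument. Two technical lemmas are proved in the appendices.

\section{Preliminaries and notation}\label{s:prelim}

\subsection{Scaling and conventions}

From now on we multiply lengths and times by $\eps$. The spheres then have diameter $\eps$, the activity is
\[N:=\eps^{1-d},\]
the velocities are unchanged, and the mean free time is $1/\bar\nu$. Fix
\[2/\bar\nu<T_0<T_1<T:=A/\bar\nu,\qquad\text{and set}\qquad \ell:=\lceil\log^2N\rceil,\quad \rho:=\eps^{1/4}.\]
Constants $c,C$ may depend on $d,T_0,T_1,T$ and on the parameters $U,V,\eta$ introduced below. They never depend on $\eps$ or on the size threshold $K$. All statements are for sufficiently small $\eps$. A quantity is \emph{negligible} if it is $O(N^{-k})$ for every $k$.

A particle is a point $z=(x,v)\in\R^d\times\R^d$. We write $\om\cap\La$ for the particles of the configuration $\om$ with position in $\La$. The equilibrium state is denoted by $\Pr$. By \cite{Al}, a.e.\ $\om$ is the initial point of a solution $(\om(t))_{t\in\R}$ of the equations of motion, which we call its \emph{evolution}. This defines a measurable flow which preserves $\Pr$ and commutes with translations. In a solution, each particle is understood to have finitely many collisions in bounded time. The evolution of a finite configuration is its motion in otherwise empty space, which is uniquely defined for Lebesgue-a.e.\ configuration. For $\La\subset\R^d$, let $G_t[\La]$ be the subgraph of $G_t$ induced by the particles which \emph{start} in $\La$.

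By the mass-transport principle, a set of particles defined in a translation covariant way has the same intensity whether the particles are located at time $0$ or at time $t$.

We often use the following instance of the area formula. Let $x(\cdot)$ and $y(\cdot)$ be Lipschitz paths. The translations $e$ for which $x(\cdot)+e$ arrives at distance $\eps$ from $y(\cdot)$ are parametrized by the time $s$ and direction $n$ of the contact, through $x(s)+e=y(s)+\eps n$. Counted with multiplicity, they have measure
\begin{equation}\label{e:area}
de=N^{-1}\big((\dot y(s)-\dot x(s))\cdot n\big)_+\,ds\,dn .
\end{equation}

\subsection{Insertion, concentration and mixing}

We say that $z_1,\dots,z_k$ \emph{fit} in $\om$ if $\om\cup\{z_1,\dots,z_k\}$ satisfies the hard-core condition.

\begin{fact}[GNZ formula \cite{NZ}]\label{f:gnz}
For measurable $F\ge0$, with $\mathbf z=(z_1,\dots,z_k)$,
\[
\E\sum_{z_1,\dots,z_k\in\om\ \mathrm{distinct}}F(\mathbf z,\om\setminus\mathbf z)=N^k\int\E\big[F(\mathbf z,\om);\ \mathbf z\text{ fits in }\om\big]\prod_{i=1}^kM(v_i)\,dz_i .
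\]
\end{fact}

The same holds with $\om(s)$ in place of $\om$, for each fixed $s$. In particular, almost sure properties persist when finitely many particles are deleted, or are inserted at Lebesgue-a.e.\ points.

\begin{fact}[Poincar\'e inequality]\label{f:poin}
If $F$ is bounded and depends on the particles in a bounded region, then
$\operatorname{Var}F\le3\,\E\sum_{z\in\om}(F(\om)-F(\om\setminus z))^2$.
\end{fact}

For functions of the positions, Wu \cite{Wu} proves this with constant $(1-\kappa\eps)^{-1}$, uniformly in the volume and boundary condition. Here $\kappa$ is the volume of the unit ball. Apply his inequality to the conditional expectation of $F$ given the positions, and use Jensen's inequality. The mean conditional variance is bounded by the same sum with constant $1$, by the Efron--Stein inequality.

\begin{fact}[Domination and mixing]\label{f:mix}
The positions are stochastically dominated by a Poisson process of intensity $N$. Moreover, let $\mathcal E$ be an event determined by $\om\cap\La$, where $\La$ is a cube of side at most $N$. Conditioning on the particles at distance more than $1$ from $\La$ changes $\Pr[\mathcal E]$ by a negligible amount, uniformly in $\mathcal E$ and in the conditioning.
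\end{fact}

Indeed, Hofer-Temmel \cite{HT} couples the hard-sphere models for any two boundary conditions as subsets of one Poisson process of intensity $N$. In this coupling every point of disagreement is joined to the boundary by a chain of Poisson points with steps at most $\eps$. The expected number of such chains with $\lfloor1/(2\eps)\rfloor$ steps starting in $\La$ is at most $N|\La|(\kappa\eps)^{\lfloor1/(2\eps)\rfloor}$.

\section{Locality of the dynamics}\label{s:local}

Suppose that some particles are removed. The disturbance spreads through collisions of the original evolution and through collisions of the new one, and it may alternate between the two. We therefore bound the components of the \emph{union} of the two collision graphs. We do so over a short time $\delta$, and for all choices of the removed set at once. Stationarity then lets us iterate the bound, an idea going back to \cite{BLLS}.

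\subsection{Linked sets}

For finite configurations $\zeta'\subseteq\zeta$, let $G(\zeta,\zeta')$ be the graph on $\zeta$ in which two particles are adjacent if they collide during $[0,\delta]$ in the evolution of $\zeta$ or in that of $\zeta'$. A finite configuration $S$ is \emph{linked} if for some $S'\subseteq S$ the graph $G(S,S')$, or its analogue for $[-\delta,0]$, is connected. A component of $G(\zeta,\zeta')$ moves autonomously in both evolutions, and so it is linked. Set
\[\|S\|:=\sum_{(x,v)\in S}(1+|v|^2).\]
By conservation of energy, in either evolution the speeds of the particles of $S$ sum to at most $\|S\|/2$. Thus, for $\delta,\eps\le1/2$,
\begin{equation}\label{e:diam}
\text{all the trajectories of a linked set $S$ together have diameter at most }\|S\|.
\end{equation}

\begin{lemma}\label{l:tree}
There is $\delta=\delta(d)\in(0,\min\{1/2,1/\bar\nu\})$ such that for every unit cube $Q$,
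\[
\sum_{k\ge1}\frac{N^k}{(k-1)!}\int_{x_1\in Q}\mathbf 1\{S\text{ is linked}\}\,e^{\|S\|/4}\prod_{i=1}^kM(v_i)\,dz_i\le CN,\qquad S=\{z_1,\dots,z_k\}.
\]
\end{lemma}

\begin{proof}
We adapt the tree estimate of \cite{BGSS} to two evolutions. Fix the velocities, the direction of time (say forward) and the labels of $S'$. Suppose that $S$ is divided into $m$ groups, each with prescribed initial data up to translation. Consider the relative placements of the groups for which different groups do not collide before time $s$ in either evolution, and $G(S,S')$ is connected. We claim that their Lebesgue measure is at most
\[\frac{(B(\delta-s))^{m-1}}{(m-1)!},\qquad B:=C(d)\,k\|S\|/N .\]
This is trivial for $m=1$. For $m>1$, consider the first collision between two groups, and parametrize the relative position of those two groups by \eqref{e:area}. Sum over the colliding pair and the two evolutions, and integrate over $n$. The resulting density in the collision time $s'$ is at most $B$. The two groups now form a single group with prescribed data, so the claim for $(m-1,s')$ applies. Integrating over $s'\in[s,\delta]$ proves the claim.

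Take $m=k$ and $s=0$. We have $\|S\|^{k-1}/(k-1)!\le8^{k-1}e^{\|S\|/8}$ and $k^{k-1}/(k-1)!\le e^k$, and $\int e^{3(1+|v|^2)/8}M(v)\,dv<\infty$. There are $2^{k+1}$ choices of $S'$ and of the direction of time. Hence the $k$-th term is at most $C(d)N(C(d)\delta)^{k-1}$, which is summable for small $\delta$.
\end{proof}

Fix this $\delta$ and let $J:=\lceil T/\delta\rceil$. The next lemma relates the infinite evolution to finite ones.

\begin{lemma}[proof in Appendix \ref{a:unique}]\label{l:unique}
There is a set of configurations of full measure, called \emph{typical}, with the following properties.
\begin{itemize}
\item[(a)] Let $\om$ be typical and let $B_r$ be the ball of radius $r$ about the origin. For all large integers $r$, the evolutions of $\om$ and $\om\cap B_r$ coincide inside $B_{r/2}$ during $[-\delta,\delta]$.
\item[(b)] Consider a solution on an interval $I$, with $0\in I\subseteq[-T,T]$, whose configuration $\om'$ at time $0$ is typical. Suppose that it is obtained from the evolution of a typical configuration by adding or changing finitely many trajectories. Then it is the evolution of $\om'$.
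\end{itemize}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
By Fact \ref{f:gnz} and Lemma \ref{l:tree}, a.s.\ each particle lies in finitely many linked subsets of $\om$. By Lemma \ref{l:unique}(a), every finite connected subgraph of $G_\delta$ is contained in a linked set. So all clusters at time $\delta$ are finite.
\end{proof}

\subsection{The influence of a particle}

A configuration is \emph{calm near} $\La$ if it has no linked subset $S$ with $\|S\|>\ell$ and $\operatorname{dist}(S,\La)\le\|S\|$. By \eqref{e:diam}, if $\om$ is calm near $\La$ and $\zeta'\subseteq\zeta\subseteq\om$ are finite, then
\begin{equation}\label{e:calm}
\text{each component $S$ of $G(\zeta,\zeta')$ with a trajectory meeting $\La$ has $\|S\|\le\ell$.}
\end{equation}
An evolution is \emph{tame from time $s$}, where $s\in[0,T]$, if $\om(s+j\delta)$ is calm near $[-N,N]^d$ for all $|j|\le J$.

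By Lemma \ref{l:tree}, the expected number of linked sets with $\|S\|\ge u$ meeting a given unit cube is at most $CNe^{-u/4}$. Summing over unit cubes shows that tameness fails with negligible probability. This remains true after one or two particles are inserted at time $s$, on the event that they fit, if we average over their positions in unit cubes and over their Gaussian velocities. To see this, use Fact \ref{f:gnz} and the Cauchy--Schwarz inequality.

\begin{lemma}\label{l:local}
\begin{itemize}
\item[(a)] In a tame evolution, a particle which visits $[-N/2,N/2]^d$ during $[0,T]$ has, on this interval, speed at most $\ell$, total displacement at most $J\ell$, and at most $J\ell$ collision partners.
\item[(b)] Let two evolutions be tame from time $s$. Suppose that at time $s$ one is obtained from the other by adding at most two particles in $[-N/4,N/4]^d$. Then at most $\ell^C$ particles have different trajectories on $[0,T]$, and (a) applies to them in both evolutions.
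\item[(c)] Let $\La$ be a cube, and let $\La^+$ be its enlargement by $2J\ell$ in every direction. There is a family of trajectories determined by $\om\cap\La^+$, the \emph{truncated evolution}, with the following property. If $\om(j\delta)$ is calm near $\La^+$ for $0\le j<J$, then it gives the true trajectories on $[0,T]$ of all particles starting in $\La$.
\end{itemize}
\end{lemma}

\begin{proof}
On each time step of length $\delta$, Lemma \ref{l:unique}(a) lets us replace the configuration by its restriction to a large ball, so that \eqref{e:calm} applies. Part (a) follows at once.

For (b), let $\zeta_1,\zeta_2$ be the two configurations at the start of a step, and let $D$ be the set of particles which have differed so far. Let $\zeta'=\zeta_1\setminus D=\zeta_2\setminus D$. A particle whose component in $G(\zeta_i,\zeta')$ avoids $D$ moves in the same way in $\zeta_i$ and in $\zeta'$. So a particle which differs during the step lies in a component of $G(\zeta_1,\zeta')$ or $G(\zeta_2,\zeta')$ that meets $D$. There are at most $2\ell|D|$ such particles, and they stay within distance $2\ell$ of the positions of $D$. Iterate $J$ times in each direction of time.

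For (c), let $\La_j$ be the enlargement of $\La$ by $(2J-j)\ell$. Set $\zeta_0:=\om\cap\La_0$. Obtain $\zeta_{j+1}$ by evolving $\zeta_j$ for time $\delta$ and keeping the particles in $\La_{j+1}$. Suppose that $\zeta_j=\om(j\delta)\cap\La_j$. Consider a particle which visits $\La_{j+1}$ during the step, in either of the two evolutions. By \eqref{e:diam} and \eqref{e:calm}, its component in the union graph starts inside $\La_j$. This component is thus contained in $\zeta_j$, and its two evolutions agree. By induction the construction is exact inside $\La_J$ throughout $[0,T]$. Particles starting in $\La$ move at most $\ell$ per step, and so never leave $\La_J$.
\end{proof}

\section{Paths which avoid the gas}\label{s:probe}

A \emph{probe} is a family $\Gamma=(\gamma_1,\dots,\gamma_m)$ of $m\le4$ continuous, piecewise linear paths on an interval $[0,t]\subseteq[0,T]$, each with at most one corner. Probes do not act on the gas. A probe is \emph{clear} on a set of times if at each such time $s$ every particle is at distance more than $\eps$ from every $\gamma_k(s)$. Kinetic theory suggests that $\Gamma$ is clear on $[0,t]$ with probability close to
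\[\pi(\Gamma):=\exp\Big(-\sum_k\int_0^t\nu(\dot\gamma_k(s))\,ds\Big).\]
We prove this on average over the Galilean boosts $\Gamma^w(s):=\Gamma(s)+sw$.

The argument is in the spirit of the Palm approach to Poisson approximation \cite{BB}. Conditioning on a hit at time $s$ amounts to inserting a particle at that time. This changes few trajectories, and a randomly boosted probe is unlikely to meet any of them. So a hit at time $s$ is nearly independent of the earlier hits.

Let $f(s)$ be the probability that $\Gamma$ is clear on $[0,s]$. It is unchanged if $\Gamma$ is translated by a uniform point of the unit cube, and we include such a translation tacitly. Apply \eqref{e:area} to the first hit, and then Fact \ref{f:gnz} at the time of that hit. We find that $f$ is Lipschitz and that
\begin{equation}\label{e:flux}
-f'(s)=\sum_k\iint\big((\dot\gamma_k(s)-v)\cdot n\big)_+\,\Pr[\mathcal E_{s,z}]\,M(v)\,dn\,dv,\qquad z=(\gamma_k(s)+\eps n,v).
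\end{equation}
Here $\mathcal E_{s,z}$ is the event that $z$ fits in $\om(s)$ and that $\Gamma$ is clear on $[0,s)$ for the evolution passing through $\om(s)\cup\{z\}$ at time $s$. Equality holds for a.e.\ $s$ at which the points $\gamma_k(s)$ are distinct, since simultaneous hits then have measure zero. The inequality $\le$ holds for a.e.\ $s$. Also $f(0)\ge1-C\eps$. In particular, for a path of speed at most $u$ and an interval of length $h$,
\begin{equation}\label{e:first}
\Pr[\text{the path is not clear on the interval}]\le C(\eps+h(1+u)).
\end{equation}

\begin{lemma}\label{l:tube}
Let $y$ be a fixed path and $\gamma$ a random path on a subinterval of $[0,T]$, both of speed at most $\ell$. Suppose that $\gamma(s)$ has density at most $C\rho^{-d}$ for every $s$. Then $\Pr[\,|\gamma(s)-y(s)|\le\eps\text{ for some }s]\le C\ell\rho^2$.
\end{lemma}

\begin{proof}
On this event the distance is at most $3\eps$ at some point of a time grid of mesh $\eps/\ell$. The probability is therefore at most $C(\ell/\eps)(\eps/\rho)^d=C\ell\eps^{3d/4-1}\le C\ell\rho^2$.
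\end{proof}

Let $\beta(\Gamma)$ be the measure of the set of times at which two paths of $\Gamma$ are within distance $\sqrt\rho$. This quantity is invariant under boosts.

\begin{proposition}\label{p:probe}
Fix $U>0$. For every probe $\Gamma$ with speeds at most $U$,
\[\int_{|w|\le U}\big|\Pr[\Gamma^w\text{ is clear on }[0,t]]-\pi(\Gamma^w)\big|\,dw\le C(\rho+\beta(\Gamma)).\]
\end{proposition}

\begin{proof}
Write $f_w$ for the function $f$ of $\Gamma^w$. Call a time $s\ge\rho$ \emph{regular} if no path has a corner in $[s-\rho,s]$, and the points $\gamma_k(s)$ are more than $\sqrt\rho$ apart. The other times have measure at most $C\rho+\beta(\Gamma)$.

Fix a regular $s$. By translation invariance, we may evaluate \eqref{e:flux} at this $s$ using the probe $s'\mapsto\Gamma(s')+(s'-s)w$ in place of $\Gamma^w$. The inserted particle $z$ then does not depend on $w$. Let $(k,n,v)$ have positive weight in \eqref{e:flux}. Up to a null set, $\mathcal E_{s,z}$ coincides with the event that the probe is clear on $[0,s]$ for the original evolution, unless one of the following occurs.
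\begin{itemize}
\item[(1)] $|v|>\rho^{-1/2}/2$.
\item[(2)] The straight trajectory of $z$ is not clear on $[s-\rho,s]$ for the original evolution.
\item[(3)] The particle $z$ fits, and one of the two evolutions is not tame from time $s$.
\item[(4)] Both evolutions are tame, and a trajectory in which they differ comes within $\eps$ of the probe during $[0,s-\rho]$.
\end{itemize}
Indeed, if (2) fails then $z$ fits. By Lemma \ref{l:unique}(b), the two evolutions then differ on $[s-\rho,s]$ only by the straight trajectory of $z$. On $[s-\rho,s)$ this trajectory avoids the $k$-th path, because the relative motion is linear and the contact at time $s$ is incoming. It avoids the other paths if (1) fails, because $s$ is regular. Earlier times are covered by (3) and (4).

Now integrate over $w,n,v$ against the weight in \eqref{e:flux}, which is at most $C(1+|v|)M(v)$. Cases (1) and (3) are negligible. Case (2) contributes at most $C\rho$, by \eqref{e:first}. In case (4), Lemma \ref{l:local}(b) leaves at most $\ell^C$ trajectories to avoid, and they do not depend on $w$. For uniform $w$, the position of each path at any time $s'\le s-\rho$ has density at most $C\rho^{-d}$. By Lemma \ref{l:tube}, case (4) contributes at most $\ell^C\rho^2\le\rho$.

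At the other times we only use that $f_w'$ is bounded. Altogether,
\[\int_{|w|\le U}\int_0^t\Big|f_w'(s)+f_w(s)\sum_k\nu(\dot\gamma_k(s)+w)\Big|\,ds\,dw\le C(\rho+\beta(\Gamma)).\]
Since $1-C\eps\le f_w(0)\le1$, the proposition follows by variation of constants.
\end{proof}

\section{Large clusters have positive density}\label{s:large}

A forest has fewer edges than vertices, while by time $T_0$ there have been about $\bar\nu T_0/2>1$ collisions per particle. Small clusters are almost always trees. Hence many collisions take place in large clusters. The statement about small clusters is a version of the recollision estimate in Lanford's theorem \cite{La}.

\begin{lemma}[proof in Appendix \ref{a:recoll}]\label{l:recoll}
Fix $k\ge2$. Consider the $k$-particle configurations with $x_1$ in a unit cube whose evolution on $[0,T_0]$ has a connected collision graph and at least $k$ collisions. Their measure with respect to $\prod M(v_i)\,dz_i$ is $o(N^{1-k})$ as $\eps\to0$.
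\end{lemma}

A particle is \emph{$(K,r)$-attached at time $t$} if it belongs to a connected subgraph of $G_t$ with at least $K$ vertices, whose initial positions have sup-norm diameter at most $r$.

\begin{proposition}\label{p:large}
There is $\eta>0$ such that, for every fixed $K$ and all $\eps<\eps_0(K)$, the particles which are $(K,\ell^2)$-attached at time $T_0$ have intensity at least $4\eta N$.
\end{proposition}

\begin{proof}
Divide $[0,T_0]$ into $m$ windows of length $h=T_0/m$. Call a collision \emph{isolated} if its two particles have no other collision in its window.

Insert, at the start of a window, two particles which would collide during that window in empty space. If both of their paths are clear, the collision takes place and is isolated, by Lemma \ref{l:unique}(b). By Fact \ref{f:gnz}, \eqref{e:area} and \eqref{e:first}, the isolated collisions in one window therefore have intensity at least
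\[\frac{Nh}2\iiint((v-v')\cdot n)_+\big[1-C(\eps+h(1+|v|+|v'|))\big]M(v)M(v')\,dn\,dv\,dv'.\]
This is at least $Nh(\bar\nu-C(\eps+h))/2$. Since $\bar\nu T_0>2$, we can fix $m$ and $\alpha>0$ such that the isolated collisions in $[0,T_0]$ have intensity at least $(1+2\alpha)N$.

Give each particle a score equal to half the number of its isolated collisions. Scores are at most $m/2$. A cluster at time $T_0$ with $k$ particles and $k-1$ collisions has total score less than $k$. By mass transport, such clusters contribute at most $N$ to the intensity of the score. The remaining clusters with fewer than $K$ particles contribute $o(N)$, by Fact \ref{f:gnz} and Lemma \ref{l:recoll}. So the particles in clusters of size at least $K$ contribute at least $\alpha N$, and have intensity at least $2\alpha N/m$.

Each of these particles lies in a connected subgraph with exactly $K$ vertices. If the particle starts in the unit cube and the evolution is tame, the initial positions of this subgraph have diameter at most $K(2J\ell+1)\le\ell^2$, by Lemma \ref{l:local}(a). Thus $\eta:=\alpha/(4m)$ works.
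\end{proof}

\section{Nearby large clusters coincide}\label{s:merge}

For $x\in\Z^d$ define the \emph{cell} $Q_x:=2x+[-\frac12,\frac12]^d$. The cells $Q_x$ and $Q_y$ are \emph{neighbors} if $|x-y|=1$. Points in neighboring cells are at distance between $1$ and $d+3$.

Fix a speed $V$. Let $\ell\le L\le\ell^3$ and $\La:=[-2L,2L]^d$. An ordered pair of particles is \emph{close at time $t$} if at that time both have speed at most $V$, and they lie in neighboring cells contained in $[-L,L]^d$. Let $Z_t$ be the number of close pairs whose members belong to two distinct components of $G_t[\La]$, each with at least $K$ vertices.

\begin{proposition}\label{p:merge}
There are constants $C$ and $K_0$ such that for all $K_0\le K\le\ell^{5d}$,
\[\int_{T_0}^T\E Z_t\,dt\le CN^2L^dK^{-1/2}.\]
\end{proposition}

We first describe the idea. Given a close pair $(a,b)$, we add two particles $p$ and $q$ at time $0$. They collide with each other. Then $p$ hits $a$ shortly before time $t$, and $q$ hits $b$ exactly at time $t$. By Proposition \ref{p:probe}, $p$ and $q$ have a fair chance of meeting nothing on the way. As $a$ is deflected only at the last moment, the rest of the collision graph survives. If $(a,b)$ is counted by $Z_t$, the collision at time $t$ merges two large components. But there are only $O(NL^d/K)$ such mergers in all.

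\subsection{Bridges}

Set $h:=K^{-1/2}$. Thus $h$ is small if $K_0$ is large, and $h\ge\ell^{-3d}\ge\rho^{1/4}$. Fix $t\in[T_0,T]$, and let $(x_a,v_a)$ and $(x_b,v_b)$ be the states at time $t$ of a close pair. A \emph{bridge} is specified by $\xi=(s,\sigma,n,n_a,n_b)$ and $u\in\R^d$, where $n,n_a,n_b$ are unit vectors and
\begin{gather*}
s\in[T_0/4,T_0/2],\qquad \sigma\in(0,h),\qquad |u-x_a-Re_1|\le1,\\
n_a\cdot e_1\ge\tfrac12,\qquad n_b\cdot e_1\ge\tfrac12,\qquad n\cdot(x_b-x_a)\ge\tfrac12|x_b-x_a| .
\end{gather*}
Here $e_1$ is the first coordinate vector and $R$ is a constant chosen below. At time $s$ the particles $p$ and $q$ leave the points $u$ and $u+\eps n$ with velocities
\[v_p=\frac{x_a-\sigma v_a+\eps n_a-u}{t-\sigma-s},\qquad v_q=\frac{x_b+\eps n_b-u-\eps n}{t-s}.\]
Before time $s$ they move in straight lines with the precollisional velocities $v_p+nn^{\mathsf T}(v_q-v_p)$ and $v_q-nn^{\mathsf T}(v_q-v_p)$. At time $t-\sigma$, $p$ collides with a particle located at $x_a-\sigma v_a$ and moving with velocity $v_a$. Both then continue in straight lines until time $t$. We call the resulting path of the second particle the \emph{deflected path} of $a$.

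For $u-x_a$ in a bounded set,
\begin{equation}\label{e:relvel}
v_q-v_p=\frac{x_b-x_a}{t-s}+O(h).
\end{equation}
Choose first $R$ and then $K_0$ large. Then
\begin{equation}\label{e:signs}
(v_a-v_p)\cdot n_a\ge1,\qquad(v_b-v_q)\cdot n_b\ge1,\qquad(v_q-v_p)\cdot n\ge1/(4T),
\end{equation}
so all three contacts are genuine collisions. All the speeds involved are bounded by a constant.

Let $\Gamma_u$ be the probe formed by the paths of $p$ and $q$ on $[0,t-2h]$. At a fixed time $s'\le t-2h$, the position of either path is an affine function of $u$. For $s'\ge s$ its linear part is $\frac{t-\sigma-s'}{t-\sigma-s}I$ for $p$, and $\frac{t-s'}{t-s}I$ for $q$. For $s'<s$ the linear part for $p$ is
\[I+(s-s')\Big(\frac{I-nn^{\mathsf T}}{t-\sigma-s}+\frac{nn^{\mathsf T}}{t-s}\Big)\ge I,\]
and for $q$ the two denominators are exchanged. Hence, if $u$ has bounded density,
\begin{equation}\label{e:spread}
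\text{each path of $\Gamma_u$ has at each time a position of density at most }Ch^{-d}.
\end{equation}

The bridge is \emph{open}, in an evolution containing $a$ and $b$, if the following hold.
\begin{itemize}
\item[(O1)] $\Gamma_u$ is clear on $[0,t-2h]$.
\item[(O2)] On $[t-2h,t]$, the particles $a$ and $b$ have no collisions. On the same interval, the paths of $p$ and $q$ and the deflected path of $a$ stay more than $\eps$ away from all particles other than $a$ and $b$.
\end{itemize}
On $[t-2h,t]$ the paths of $p$ and $a$ remain within $Ch$ of $x_a$, and those of $q$ and $b$ remain within $Ch$ of $x_b$. So these four particles have no contacts other than the prescribed ones. If the bridge is open, then adding $p$ and $q$ and deflecting $a$ gives a solution on $[0,t]$. By Lemma \ref{l:unique}(b), it is the evolution of $\om\cup\{p,q\}$. Its collisions are those of $\om$ together with exactly three more: $pq$, $pa$ and $qb$.

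Let $\mathrm{op}_t(a,b)\in[0,1]$ be the fraction of the parameters $(\xi,u)$ for which the bridge is open.

\begin{lemma}\label{l:open}
There is a constant $c_0>0$ such that, for each $t\in[T_0,T]$, the expected number of close pairs with $\mathrm{op}_t(a,b)<c_0$ is at most $ChN^2L^d$.
\end{lemma}

\begin{proof}
Fix two neighboring cells. Choose $a$ and $b$ independently of $\om$, with positions uniform in these cells and with Gaussian velocities conditioned to have size at most $V$. Let $\hat\om$ be the evolution passing through $\om(t)\cup\{a,b\}$ at time $t$. By Fact \ref{f:gnz}, it suffices to show that the probability that $a,b$ fit and $\mathrm{op}_t(a,b)<c_0$ in $\hat\om$ is at most $Ch$.

Let $X$ be the fraction of $(\xi,u)$ for which $\Gamma_u$ is clear for $\om$. Let $\bar X$ be the average of $\pi(\Gamma_u)$ over $(\xi,u)$. Since speeds are bounded, $\bar X\ge3c_0$ for a constant $c_0>0$. Let $Y$ be the fraction of $(\xi,u)$ for which $\Gamma_u$ is clear for $\om$ but the bridge is not open in $\hat\om$. Then $\mathrm{op}_t(a,b)\ge X-Y$. By Markov's inequality it is enough to prove
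\begin{equation}\label{e:XY}
\E|X-\bar X|\le C\rho^{1/4}\qquad\text{and}\qquad\E[Y;\ a,b\text{ fit}]\le Ch.
\end{equation}

For the first bound, fix $x_a,x_b,\xi$, and write $\Delta(\Gamma):=|\Pr[\Gamma\text{ is clear}]-\pi(\Gamma)|$. Let $\langle\cdot\rangle$ denote the average over independent uniform $u,u'$. Since $\pi(\Gamma_u\cup\Gamma_{u'})=\pi(\Gamma_u)\pi(\Gamma_{u'})$, expanding the square gives, for each $v_a$,
\[\E\big\langle\mathbf 1\{\Gamma_u\text{ is clear}\}-\pi(\Gamma_u)\big\rangle^2\le\big\langle\Delta(\Gamma_u\cup\Gamma_{u'})+2\Delta(\Gamma_u)\big\rangle .\]
Up to a translation, the probe with data $(v_a,u,u')$ is the boost by $v_a$ of the probe with data $(0,\tilde u,\tilde u')$, where $\tilde u=u+(t-s)v_a$ and $\tilde u'=u'+(t-s)v_a$. The points $\tilde u,\tilde u'$ range over a ball of bounded radius about $x_a$. Fix them, and integrate over $v_a$ using Proposition \ref{p:probe}. It remains to bound the average of $\beta$ over $\tilde u,\tilde u'$.

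The two paths of one bridge have relative speed at least $c$, by \eqref{e:relvel}. They are thus within $\sqrt\rho$ of each other for a time at most $C\sqrt\rho$. By \eqref{e:spread}, two paths of different bridges are that close for an average time at most $Ch^{-d}\rho^{d/2}\le C\sqrt\rho$, where we used $h\ge\ell^{-3d}$. So the displayed second moment has average at most $C\sqrt\rho$. The first bound in \eqref{e:XY} follows by the Cauchy--Schwarz inequality.

For the second bound, consider five paths on $[t-2h,t]$: the straight paths of $a$ and $b$, the paths of $p$ and $q$, and the deflected path of $a$. By \eqref{e:first}, all five are clear for $\om$ except with probability $Ch$. In that case (O2) holds in $\hat\om$, by Lemma \ref{l:unique}(b).

Next suppose that $\Gamma_u$ is clear for $\om$ but not for $\hat\om$. Then it meets a trajectory in which the two evolutions differ. These trajectories do not depend on $u$. Outside an event of negligible probability, there are at most $\ell^C$ of them and they have speed at most $\ell$, by Lemma \ref{l:local}(b). By \eqref{e:spread} and Lemma \ref{l:tube}, the fraction of such $u$ is at most $\ell^C\rho^2\le h$.
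\end{proof}

\subsection{Proof of Proposition \ref{p:merge}}

Call a collision a \emph{merger} if it joins two distinct components of the growing graph $G_t[\La]$, $t\le T$, each with at least $K$ vertices. Let $H(\om)$ be the number of mergers. Each merger lowers the number of such large components by one. That number goes up only when at least $K$ vertices enter a large component for the first time. So $H\le|\om\cap\La|/K$, and
\begin{equation}\label{e:H}
\E H\le CNL^d/K.
\end{equation}

Let $\mathcal B(\om)$ be the set of initial states $(z_p,z_q)$ of open bridges, over all $t\in[T_0,T]$ and all pairs $(a,b)$ counted by $Z_t$. Both $p$ and $q$ start within bounded distance of $x_a$, and hence in $\La$. So, in the evolution of $\om\cup\{p,q\}$, the collision $qb$ is a merger. A given merger arises in this way from at most two pairs $(p,q)$, since $q$ takes part in it and $p$ is the first collision partner of $q$. Apply Fact \ref{f:gnz} at time $0$. The Gaussian weights are bounded below, and so
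\begin{equation}\label{e:B}
2\,\E H\ge cN^2\,\E\operatorname{Leb}(\mathcal B(\om)).
\end{equation}

Given $\om$, a point of $\mathcal B(\om)$ determines $(a,b,t,\xi,u)$, since these can be read off from the first two collisions of $p$ and of $q$. Let us compute the Jacobian. Free flight and the collision rule preserve Lebesgue measure, so \eqref{e:area} gives
\[dz_p\,dz_q=N^{-1}\,(v_q-v_p)\cdot n\ ds\,dn\,du\,dv_p\,dv_q .\]
Put $t':=t-\sigma$. With $s,n,u$ fixed, the condition that $p$ hits $a$ at time $t'$ in direction $n_a$ gives
\[dv_p=N^{-1}(t'-s)^{-d}\,(v_a-v_p)\cdot n_a\ dt'\,dn_a .\]
In the same way, $dv_q=N^{-1}(t-s)^{-d}(v_b-v_q)\cdot n_b\,dt\,dn_b$. By \eqref{e:signs},
\[dz_p\,dz_q\ge cN^{-3}\,dt\,d\xi\,du.\]
The parameters $(\xi,u)$ have total measure at least $ch$. Therefore
\[\operatorname{Leb}(\mathcal B(\om))\ge cN^{-3}h\int_{T_0}^T\ \sum_{(a,b)\text{ counted by }Z_t}\mathrm{op}_t(a,b)\,dt .\]
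Combining this with \eqref{e:H}, \eqref{e:B} and Lemma \ref{l:open}, we obtain
\[\int_{T_0}^T\E Z_t\,dt\le CN^2L^d\Big(\frac1{Kh}+h\Big).\]
Since $h=K^{-1/2}$, this is the required bound. \qed

\section{A block event of high probability}\label{s:block}

So far $K$ is a constant, while the dynamics is known to be local only on scales beyond $\ell$. An error of $K^{-1/2}$ per cell is too large for a union bound over a box of that size. We therefore use Proposition \ref{p:merge} twice. The first use produces clusters with order $N$ particles. This allows a second use with $K$ a high power of $\ell$.

Let $(t_0,t_1)$ be $(T_0,T_1)$ or $(T_1,T)$. Let $r\in\{\ell^2,8\ell^2\}$, $L:=2r$ and $\La:=[-2L,2L]^d$. Given $K,V,\eta$ and $t\in[t_0,t_1]$, let $W_t(x)$ be the set of particles which
\begin{itemize}
\item lie in $Q_x$ and have speed at most $V$ at time $t$, and
\item belong to a component of $G_{t_0}[2x+[-L,L]^d]$ with at least $K$ vertices.
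\end{itemize}
Neighboring cells $Q_x,Q_y\subset[-L,L]^d$ are \emph{joined at time $t$} if $W_t(x)$ and $W_t(y)$ both have at least $\eta N$ elements, and one component of $G_t[\La]$ contains more than half of each.

\begin{proposition}\label{p:join}
For every $\eta>0$ there are $V,K_0,C$ with the following property. Let $K_0\le K\le\ell^{5d}$, and suppose that the particles which are $(K,r)$-attached at time $t_0$ have intensity at least $4\eta N$. Then there is a deterministic $t\in[t_0,t_1]$ at which the expected number of pairs of neighboring cells in $[-L,L]^d$ that are not joined is at most $CL^dK^{-1/2}$.
\end{proposition}

\begin{proof}
Choose $V$ with $\int_{|v|>V}M\le\eta$. We first show that for every $t\in[t_0,t_1]$,
\begin{equation}\label{e:conc}
\Pr[\,|W_t(0)|<\eta N]\le\ell^C/N .
\end{equation}
Let $F:=\min\{|W_t(0)|,2N\}$. Let $\tilde F$ be the same quantity computed from the truncated evolution for the cube $[-L,L]^d$. The two agree if the evolution is tame from time $0$. In that case, every $(K,r)$-attached particle which is in $Q_0$ at time $t$ with speed at most $V$ belongs to $W_t(0)$, because $1+J\ell+r\le L$. The cap at $2N$ has a negligible effect on the mean, by Poisson domination. Hence $\E\tilde F\ge2\eta N$.

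We now apply Fact \ref{f:poin}. Only particles $z$ in a cube of volume $\ell^C$ contribute. The expected number of them for which $\om$ or $\om\setminus z$ fails to be tame is negligible. For $\om$ this follows from the Cauchy--Schwarz inequality, and for $\om\setminus z$ from Fact \ref{f:gnz}.

If both are tame, Lemma \ref{l:local} shows that at most $\ell^C$ particles either have a changed trajectory or collide with such a particle in one of the two evolutions. A component of $G_{t_0}[[-L,L]^d]$ containing none of them is a component for both evolutions. So at most $K\ell^C$ particles lie in a component of size less than $K$ for one evolution and not for the other. It follows that $|\tilde F(\om)-\tilde F(\om\setminus z)|\le K\ell^C$. As $K\le\ell^{5d}$, we get $\operatorname{Var}\tilde F\le N\ell^{C}$, and \eqref{e:conc} follows from Chebyshev's inequality.

Now suppose that $|W_t(x)|,|W_t(y)|\ge\eta N$ but the two cells are not joined. Let $\alpha_i$ and $\alpha_i'$ be the fractions of $W_t(x)$ and $W_t(y)$ in the $i$-th component of $G_t[\La]$. We claim that $\sum_i\alpha_i\alpha_i'\le1/2$. This is clear if all $\alpha_i\le1/2$. If $\alpha_j>1/2$, then $\alpha_j'\le1/2$, and the sum is at most $\alpha_j\alpha_j'+(1-\alpha_j)(1-\alpha'_j)\le1/2$.

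Every component of $G_t[\La]$ meeting $W_t(x)\cup W_t(y)$ has at least $K$ vertices. So these two cells contribute at least $\eta^2N^2/2$ pairs to $Z_t$. By Proposition \ref{p:merge}, there is $t\in[t_0,t_1]$ with $\E Z_t\le CN^2L^dK^{-1/2}$. Together with \eqref{e:conc}, this completes the proof.
\end{proof}

\begin{proposition}\label{p:block}
Take $(t_0,t_1)=(T_1,T)$, $r=8\ell^2$ and $K=\ell^{5d}$. There are constants $\eta,V>0$ and a time $t=t(\eps)\le T$ such that, with probability tending to $1$ as $\eps\to0$, all neighboring cells in $[-L,L]^d$ are joined at time $t$.
\end{proposition}

\begin{proof}
Let $\eta_0$ be the constant from Proposition \ref{p:large}. Apply Proposition \ref{p:join} with $\eta_0$, the interval $[T_0,T_1]$, $r=\ell^2$ and a constant $K$. The number of pairs of neighboring cells is of order $L^d$. So if $K$ is large enough, some fixed pair is joined with probability at least $1/2$. On that event, a fixed cell contains at least $\eta_0N/2\ge\ell^{5d}$ particles of a single component of $G_t[[-4\ell^2,4\ell^2]^d]$, at a fixed time $t\le T_1$.

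Thus the particles which are $(\ell^{5d},8\ell^2)$-attached at time $T_1$ have intensity at least $\eta_0N/4$. Apply Proposition \ref{p:join} again, with $\eta:=\eta_0/16$ and the parameters in the statement. The expected number of pairs which are not joined is at most $C\ell^{2d}\ell^{-5d/2}$, which tends to $0$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}(ii)}\label{s:proof}

Keep the parameters of Proposition \ref{p:block}, so that $L=16\ell^2$. Call $y\in\Z^d$ \emph{good} if the event of that proposition, translated by $Ly$, occurs. Otherwise call it \emph{bad}. If $y$ is good, then a single cluster of $G_t$ contains more than half of $W_t(x)$ for every cell $Q_x\subset Ly+[-L,L]^d$. The cubes of adjacent sites share a cell, and $W_t(x)$ does not depend on $y$. So an infinite nearest-neighbor path of good sites yields an infinite cluster of $G_t\subseteq G_T$.

The field of good sites has no finite range of dependence, since a very fast particle can affect many blocks. We deal with this by covering the bad sites with cubes of varying sizes, each of which has a cost exponential in its size.

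\emph{Obstacles.} An \emph{obstacle} has a center $y\in\Z^d$, an integer radius $k\ge1$, and one of $J+1$ types.
\begin{itemize}
\item An obstacle of type $j\in\{0,\dots,J-1\}$ \emph{occurs} if $\om(j\delta)$ contains a linked set $S$ which has a particle in $Ly+[-L/2,L/2]^d$ and satisfies $\max\{\ell,(k-1)L\}<\|S\|\le kL$.
\item An obstacle of type $*$ has $k=1$. It occurs if $y$ is bad for the truncated evolution of the cube $Ly+\La$.
\end{itemize}
The \emph{cube} of an obstacle is $y+[-5k,5k]^d$. Whether $y$ is good depends only on the trajectories of the particles starting in $Ly+\La$, and $\La^+\subset[-3L,3L]^d$. By Lemma \ref{l:local}(c), every bad site therefore lies in the cube of an occurring obstacle.

We claim that there is $\chi=\chi(\eps)\to0$ such that, for any obstacles with disjoint cubes and radii $k_1,\dots,k_m$,
\begin{equation}\label{e:product}
\Pr[\text{all of them occur}]\le\chi^{k_1+\dots+k_m}.
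\end{equation}
Suppose first that all have the same type $j$. The corresponding linked sets are disjoint, by \eqref{e:diam}. Apply Fact \ref{f:gnz} at time $j\delta$ and drop the requirement that the sets fit. The integral factorizes. Since $\max\{\ell,(k-1)L\}\ge k\ell$, Lemma \ref{l:tree} bounds it by $\prod_i CNL^de^{-k_i\ell/4}$, which has the required form.

Suppose next that all have type $*$. Each event is determined by the initial configuration in $Ly+[-3L,3L]^d$, and has probability $o(1)$ by Proposition \ref{p:block} and Lemma \ref{l:local}(c). These regions are at distance at least $L$ from one another. By Fact \ref{f:mix}, each event has conditional probability $o(1)$ given the others.

In general, some type carries at least a fraction $1/(J+1)$ of $\sum_ik_i$. So \eqref{e:product} holds after replacing $\chi$ by $\chi^{1/(J+1)}$.

\emph{Paths of bad sites.} Distances on $\Z^d$ are now taken in the sup-norm, and a $*$-path is a path with steps of length $1$ in this norm. Suppose that a $*$-path of bad sites leads from $y$ to a site at distance $D\ge0$. Cover it by finitely many cubes of occurring obstacles. Go through these in order of decreasing radius, keeping each cube that is disjoint from those already kept. The kept cubes, tripled about their centers, still cover the path. Hence there are occurring obstacles $(y_i,k_i)_{i=1}^m$ with disjoint cubes such that
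\[|y_1-y|\le15k_1,\qquad|y_{i+1}-y_i|\le16(k_i+k_{i+1}),\qquad D\le32\sum_ik_i .\]
Given the radii, there are at most $\prod_iCk_i^{2d}$ choices of centers and types. By \eqref{e:product}, the probability that such a path exists is at most
\begin{equation}\label{e:path}
2^{-D}\sum_{m\ge1}\Big(\sum_{k\ge1}Ck^{2d}(2^{32}\chi)^k\Big)^m=2^{-D}\,o(1),
\end{equation}
where $o(1)\to0$ as $\eps\to0$, uniformly in $D$.

\emph{Conclusion.} Restrict attention to the plane $\Z^2\times\{0\}^{d-2}$. Suppose that the origin is not on an infinite good path in this plane. Then either it is bad, or it is surrounded by a $*$-circuit of bad sites. Such a circuit passes through $De_1$ for some $D\ge1$, and reaches distance $D$ from that site. Summing \eqref{e:path} over $D$, we see that for all $\eps$ below some $\eps_0$ the origin lies on an infinite good path with probability at least $1/2$.

On this event $Q_0$ contains, at time $t$, at least $\eta N/2$ particles of an infinite cluster of $G_T$. So the particles in infinite clusters have intensity at least $\eta N/4$, and by ergodicity an infinite cluster exists a.s. In the original units this is Theorem \ref{thm:main}(ii), with $\theta=\eta/4$. \qed

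\section{Concluding remarks}

The constant $2$ enters only through Proposition \ref{p:large}, and we do not expect it to be optimal. The rest of the proof works for any $T_0>0$ at which the conclusion of that proposition holds.

\begin{question}
Does $\tc(\eps)/\tau_\eps$ converge, as $\eps\to0$, to the time at which the kinetic cluster size distribution of \cite{PSW} starts to lose mass?
\end{question}

Our argument shows that a positive fraction of the particles lie in infinite clusters, but it does not prove that the infinite cluster is unique. It also relies on low density throughout.

\begin{question}
Is the infinite cluster unique? Does an infinite cluster form in finite time in every translation invariant equilibrium state, at every activity?
\end{question}

\appendix

\section{Proof of Lemma \ref{l:unique}}\label{a:unique}

Here $\eps$ is fixed and $r\to\infty$ through the integers. Call a solution \emph{$r$-slow} if every particle satisfies $\int|v_i(t)|^2\mathbf 1\{x_i(t)\in B_r\}\,dt\le r^{1/4}$. Divide $[-T,T]$ into steps by the multiples of $r^{-1/2}$. Almost surely, the following hold for all large $r$.
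\begin{itemize}
\item[(1)] The evolution of $\om$ on $[-T,T]$ is $r$-slow.
\item[(2)] At each division time, no chain of more than $r^{1/4}$ distinct particles, with consecutive distances at most $2\eps$, starts in $B_r$. Also, every finite subconfiguration at such a time has a uniquely defined evolution.
\item[(3)] Every linked set $S\subseteq\om\cap B_r$ has $\|S\|\le r^{1/4}$.
\end{itemize}
For (1), let $k:=5(d+2)$. By stationarity, $\sum_i\int_{-T}^T|v_i|^{2k}\mathbf 1\{x_i\in B_r\}\,dt$ has mean $O(r^d)$. By the Borel--Cantelli lemma it is eventually at most $r^{d+2}$. H\"older's inequality then bounds each integral in the definition of slowness by $Cr^{1/5}$. For (2), the expected number of chains with $m$ steps is at most $N|B_r|(2^d\kappa\eps)^m$, and the second assertion follows from Fact \ref{f:gnz}. Statement (3) follows from Lemma \ref{l:tree}. Call $\om$ typical if (1)--(3) hold for all large $r$.

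Let $\om$ be typical and $r$ large. We claim that an $r$-slow solution which agrees with $\om$ in $B_r$ at time $0$ agrees with the evolution of $\om$ inside $B_{r/2}$.

In either solution, the distance traveled by a particle inside $B_r$ during one step is at most $(r^{-1/2}r^{1/4})^{1/2}<\eps/2$. Suppose that the two solutions agree in $B_{r'}$ at the start of a step, where $r/2\le r'\le r$. At that time, group the particles into components by joining those at distance at most $2\eps$. Consider a particle which visits $B_{r'-r^{1/4}}$ during the step, in either solution. By (2), its component lies in $B_{r'}$ together with its $2\eps$-neighborhood, and so is the same in both solutions. This component touches no other particle during the step, in either solution. It therefore moves in the same way in both. Thus the two solutions agree in $B_{r'-r^{1/4}}$ throughout the step. There are $O(r^{1/2})$ steps, so the total loss of radius is $O(r^{3/4})$. This proves the claim.

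The clusters of the evolution of $\om\cap B_r$ on $[0,\delta]$ and on $[-\delta,0]$ are linked. By (3) and conservation of energy, this evolution is $r$-slow on $[-\delta,\delta]$, which gives (a). The solution in (b) is $r$-slow for all large $r$, because it differs from a typical evolution in finitely many trajectories, each of bounded speed. The claim, applied to $\om'$, gives (b). \qed

\section{Proof of Lemma \ref{l:recoll}}\label{a:recoll}

Exactly $k-1$ collisions join two previously unconnected groups. Call them \emph{tree collisions}, and fix the sequence $(i_m,j_m)_{m<k}$ of pairs involved; there are finitely many choices. As in the proof of Lemma \ref{l:tree}, parametrize the configuration by $x_1$, the initial velocities $\mathbf v$, and the times $t_1<\dots<t_{k-1}$ and directions $n_1,\dots,n_{k-1}$ of the tree collisions. By \eqref{e:area}, the Jacobian is at most $N^{1-k}(2|\mathbf v|)^{k-1}$. By dominated convergence it suffices to prove the following: for a.e.\ fixed $(\mathbf v,\mathbf t,\mathbf n)$ and all small $\eps$, a configuration with these parameters has no other collision in $[0,T_0]$.

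The parameters define a motion of $k$ points. At time $t_m$, the groups of $i_m$ and $j_m$ are placed so that these two points coincide, and their velocities are changed by the collision rule with direction $n_m$. No other collisions are performed. Until their first non-tree collision, the spheres have the same velocities as the points, and their relative positions within each group differ from those of the points by at most $k\eps$. We claim that for a.e.\ parameter and every $m$:
\begin{itemize}
\item[$(H_m)$] If all points continue in straight lines after $t_m$, then no two points of the same group meet at a time $t\ge t_m$, except $i_m$ and $j_m$ at time $t_m$.
\end{itemize}
This suffices. Between $t_m$ and the next tree collision (or $T_0$), the spheres $i_m$ and $j_m$ move apart. All other distances within a group are bounded below, independently of $\eps$.

Assume $(H_{m-1})$, which is vacuous for $m=1$. Let $S\ni i_m$ and $S'\ni j_m$ be the groups that merge at $t_m$. Two operations preserve the measure on the parameters: rotating all the initial velocities and earlier collision directions of $S'$, and adding a constant vector to the initial velocities of $S'$. The second shows that a.e.\ the incoming velocities of $i_m$ and $j_m$ differ, so these two points separate after $t_m$. Pairs which were already in one group, and contain neither $i_m$ nor $j_m$, are covered by $(H_{m-1})$.

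Every remaining pair $\{i,j\}$ a.e.\ occupies distinct positions at time $t_m$. If it contains $i_m$ or $j_m$, this follows from $(H_{m-1})$. Otherwise we may take $i\in S$ and $j\in S'$. Coincidence would mean that the nonzero vectors $x_i-x_{i_m}$ and $x_j-x_{j_m}$ are equal, which happens only for a null set of rotations of $S'$.

Hence $i$ and $j$ can meet later only if their relative velocity is parallel to their nonzero relative position at time $t_m$. If neither is deflected at $t_m$, this holds only for a null set of the vectors added to the velocities of $S'$. If exactly one is deflected, vary $n_m$. The outgoing velocity ranges over a sphere of positive radius, and a line meets this sphere in at most two points. These correspond to a null set of directions $n_m$. This proves $(H_m)$. \qed

\end{document}
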